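\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZFCm}{\mathrm{ZFC}^-}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cat}{{}^\frown}
\newcommand{\eps}{\mathrel{\varepsilon}}
\newcommand{\seq}[1]{\langle #1\rangle}
\title{The consistency strength of NFB:\\ NFUB without urelements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Solovay proved that NFUB is equiconsistent with $\ZFCm$ + ``There is a weakly compact cardinal''. We prove that the same is true when urelements are forbidden, that is, for the corresponding extension of Quine's NF. The method also gives the exact strength of NF itself and of the NF versions of NFUA and NFUM.
\end{abstract}

\tableofcontents

\section{Introduction}

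\subsection{NF, NFU and their extensions}

Quine's NF has as axioms extensionality and comprehension for stratified formulas. Jensen's NFU \cite{Jen} allows urelements. Following \cite{Sol}, we count Infinity, Choice and a type-level pair among the axioms of NFU. NF proves Infinity but refutes Choice \cite{Sp53}.

Write $USC(X)=\{\{x\}\mid x\in X\}$. A set $X$ is \emph{Cantorian} if it is equipotent with $USC(X)$, and \emph{strongly Cantorian} if the map $x\mapsto\{x\}$ on $X$ is a set. Ordinals are isomorphism classes of well-orderings, and an ordinal is Cantorian if the fields of its members are. Replacing points by their singletons induces an operation $T$ on ordinals. The order type of the set of all ordinals is $\Omega$. We consider three axioms. The first goes back to Henson \cite{Hen}, and the others are due to Holmes \cite{H01}.
\begin{description}
\item[Cantorian Sets.] Every Cantorian set is strongly Cantorian.
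\item[Small Ordinals.] For each formula $\varphi(\alpha)$, stratified or not and with parameters allowed, there is a set $s$ such that a Cantorian ordinal $\alpha$ lies in $s$ iff $\varphi(\alpha)$. We say that $s$ \emph{codes} this class of Cantorian ordinals.
\item[Large Ordinals.] For each non-Cantorian ordinal $\alpha$ there is a natural number $n$ with $T^n(\Omega)<\alpha$.
\end{description}
Adding to NFU the first axiom, the first two, or all three gives NFUA, NFUB and NFUM. We write NFA, NFB and NFM for the same extensions of NF.

The strengths of the theories with urelements are known. NFU is equiconsistent with TSTI, the simple theory of types with Infinity \cite{Jen}. Solovay showed that NFUA is equiconsistent with ZFC plus the scheme asserting, for each $n$, that there is an $n$-Mahlo cardinal; see Enayat \cite{En04,En26}. NFUB is the subject of Solovay's paper \cite{Sol}. Holmes \cite{H01} showed that NFUM is equiconsistent with KMU. This is Kelley--Morse set theory with a predicate, allowed in comprehension, for a nonprincipal $\mathrm{Ord}$-complete ultrafilter on the classes of ordinals.

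Much less has been known without urelements. Holmes and Wilshaw \cite{HW} proved that NF is consistent, using cardinals beyond $\beth_\omega$. Holmes has conjectured that NF is no stronger than TSTI \cite{H00}. It is suggested in \cite{HW} that the strong axioms should also be within reach of the method there, but we know of no earlier proof that even NFA is consistent relative to a large cardinal.

\subsection{NFB}

Our main result adds a fully extensional theory to Solovay's theorem.

\begin{theorem}\label{main}
If one of these theories is consistent, then so are the other two:
\begin{enumerate}
\item NFB;
\item NFUB;
\item $\ZFCm$ + ``There is a weakly compact cardinal''.
\end{enumerate}
\end{theorem}

Urelements make no difference to consistency strength at the other three levels either.

\begin{theorem}\label{others}
NF is equiconsistent with NFU, NFA with NFUA, and NFM with NFUM. In particular, NF has exactly the strength of TSTI.
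\end{theorem}

Remarks:
\begin{enumerate}
\item $\ZFCm$ is ZFC, formulated with collection, without the power set axiom. A cardinal is weakly compact if it is strongly inaccessible and has the tree property.
\item The equiconsistency of (2) and (3) in Theorem~\ref{main} is Solovay's. We use his construction of a model of ZFC with an automorphism, but replace the passage from that model to a model of NFU.
\item We build a model of Holmes's tangled type theory \cite{H95} from scratch. Its overall design is taken from \cite{HW}: a permutation model indexed by descending paths of types, in which the types code one another in a way that lower types cannot detect. In place of the litters and near-litters of \cite{HW} we use a generic bipartite graph and finite supports. The resulting model has least supports, and these let us identify its Cantorian sets.
\end{enumerate}

Section~\ref{lower} extracts a weakly compact cardinal from NFB. Section~\ref{upper} reduces the converse to a main lemma on automorphisms. Section~\ref{tangled} builds the tangled types, and Section~\ref{auto} proves the main lemma. Theorem~\ref{others} is proved in Section~\ref{post}.

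\section{Getting a weakly compact cardinal}\label{lower}

\subsection{Outline}

We follow the argument of Holmes and Solovay \cite[Section 2]{Sol}, except that we have no axiom of choice. So we work only with classes of ordinals until we reach the constructible sets. Fix a model of NFB. In this section, ``definable'' means definable in that model by an arbitrary formula with parameters.

\subsection{The Cantorian ordinals}\label{cantord}

We use some standard facts of NF \cite{Hen}. The operation $T$ is an order isomorphism of the ordinals onto a proper initial segment, and the least ordinal outside its range is an initial ordinal. Also, $T$ commutes with G\"odel pairing and with the passage to the next initial ordinal. By Cantorian Sets, the Cantorian ordinals are exactly those fixed by $T$, and they form an initial segment $C$. It contains $\omega$ and is closed under pairing. So Small Ordinals codes definable relations on $C$ as well as definable subclasses.

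\begin{lemma}\label{C}
\begin{enumerate}
\item $C$ is not a set. Hence every set of ordinals that includes $C$ has a non-Cantorian member.
\item Every nonempty definable subclass of $C$ has a least element.
\item A definable function into $C$ whose domain is $C$, or the set of ordinals below some $\alpha\in C$, is the restriction of a set function. In the second case its range is bounded in $C$.
\item For each $\alpha\in C$ there is $\alpha'\in C$ such that no definable function maps the ordinals below $\alpha$ onto those below $\alpha'$.
\item Every definable tree on a subclass of $C$, of height $C$ and with levels bounded in $C$, has a definable cofinal branch.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $T$ is not onto, some ordinal is not in $C$. A least such ordinal would be fixed by $T$.

(2) Take the least ordinal in a code.

(3) If $r$ codes the graph, send $x$ to the least $y$ with $\seq{x,y}\in r$. In the second case the range is a set, so by (1) its downward closure is not $C$.

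(4) The next initial ordinal after $\alpha$ exists and is fixed by $T$. Apply (3).

(5) Let $r$ code the tree order, and let $l$ code the relation ``$x$ is on level $\alpha$''. Let $g$ be a set function such that, for $\alpha\in C$, the ordinal $g(\alpha)\in C$ strictly bounds level $\alpha$. Consider those $\beta$ for which there is a set function $b$ on the ordinals below $\beta$ such that, for all $\alpha<\beta$ and $\alpha'<\alpha$,
\[ b(\alpha)<g(\alpha),\qquad \seq{b(\alpha),\alpha}\in l,\qquad \seq{b(\alpha'),b(\alpha)}\in r. \]
These $\beta$ form a set, and it includes $C$ by (3). So it has a non-Cantorian member. The restriction of a corresponding $b$ to $C$ takes values in $C$ and is a branch.
\end{proof}

\subsection{A model of $\ZFCm$}\label{unroll}

A quantifier over definable subclasses of $C$ can be replaced by a quantifier over codes. So $C$, with these subclasses, satisfies full second-order comprehension. We now apply the usual interpretation of set theory in second-order arithmetic \cite[VII.3--4]{Sim}, with $C$ in place of $\omega$. Let $H$ consist of the definable well-founded extensional relations with a top on subclasses of $C$, taken up to isomorphism. Let $\kappa$ be the ordinal of $H$ represented by $C$.

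The structure $H$ satisfies extensionality, foundation, pairing, union, infinity and full separation. In $H$, every set injects into $\kappa$, well-founded extensional relations have transitive collapses, $L_\alpha$ exists for every ordinal $\alpha$, and condensation holds. None of this uses choice or collection. The subsets of $\kappa$ in $H$ are the definable subclasses of $C$. By Lemma~\ref{C}, $\kappa$ is a regular limit cardinal of $H$, and every $\kappa$-tree of $H$ on a subset of $\kappa$ has a branch.

Let $\Theta$ be the least cardinal of $L^H$ above $\kappa$ if there is one, and the class of ordinals of $H$ otherwise. Put $W=(L_\Theta)^H$. By condensation, $W$ contains all constructible subsets of $\kappa$, and in $W$ every nonempty set is a surjective image of $\kappa$.

\begin{lemma}
$W$ is a model of $\ZFCm$.
\end{lemma}

\begin{proof}
Let $f:\kappa\to\Theta$ be definable over $W$. For $i<\kappa$ take the $<_L$-least well-ordering of a subset of $\kappa$ of type $f(i)$. By separation, the ordered sum of these well-orderings exists in $H$. So $f$ is bounded by an ordinal of $H$. If $\Theta\in H$, the sum is constructible and has size at most $\kappa$ in $L^H$, so its type is below $\Theta$. In both cases $f$ is bounded below $\Theta$. This gives collection, and hence reflection to the levels $L_\beta$ with $\beta<\Theta$. Reflection gives separation, and the other axioms are immediate.
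\end{proof}

\subsection{$\kappa$ is weakly compact in $W$}

By condensation, the regular limit cardinal $\kappa$ is strongly inaccessible in $W$. For the tree property we check that the usual proof \cite[Chapter 17]{Jech} runs in $H$.

Let $S\in W$ be a $\kappa$-tree on $\kappa$. Choose $\beta<\Theta$ such that $L_\beta$ contains $S$ and is $\Sigma_n$-elementary in $W$, for a sufficiently large fixed $n$. In $W$, enumerate the subsets of $\kappa$ in $L_\beta$ as $\seq{A_i\mid i<\kappa}$. Put $A_i^1=A_i$ and $A_i^0=\kappa\setminus A_i$. The binary sequences $t\in W$ of length less than $\kappa$ for which $\bigcap_i A_i^{t(i)}$ is unbounded form a $\kappa$-tree of size $\kappa$. A branch in $H$ gives a nonprincipal ultrafilter on the $A_i$. Since $\kappa$ is regular in $H$, any family in $H$ of fewer than $\kappa$ members of this ultrafilter has nonempty intersection.

The ultrapower of $L_\beta$, formed with the functions in $L_\beta$, is therefore well-founded. It collapses to a level of $L^H$, and the embedding has critical point $\kappa$. The predecessors of a node on level $\kappa$ of the image of $S$ form a branch through $S$. This branch is constructible, so it lies in $W$.

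Thus the consistency of NFB implies that of theory (3) in Theorem~\ref{main}.

\section{Getting a model of NFB}\label{upper}

\subsection{Solovay's automorphism}

We quote the following from \cite[Sections 3.6, 4 and 5]{Sol}.

\begin{theorem}[Solovay]\label{solovay}
Suppose that $\ZFCm$ + ``There is a weakly compact cardinal'' is consistent. Then there is a model $N$ of $\mathrm{ZFC}+V=L$ with an automorphism $j$ that moves an ordinal, such that:
\begin{enumerate}
\item the ordinals fixed by $j$ form an initial segment;
\item for every class of fixed ordinals that is definable with parameters in $\seq{N,\in,j}$, some $s\in N$ has exactly the members of that class as its fixed ordinal members.
\end{enumerate}
\end{theorem}

\subsection{The main lemma and its consequence}

\begin{lemma}[Main lemma]\label{mainlemma}
Let $N$ be a model of ZFC, $j$ an automorphism of $N$, and $\xi$ an ordinal of $N$ with $\xi<j(\xi)$. There are a model $Q$ of NF and a map $o$, both definable in $\seq{N,\in,j}$ from $\xi$, with these properties.
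\begin{enumerate}
\item $o$ is an order isomorphism of the ordinals of $Q$ onto an initial segment of the ordinals of $N$ containing $\xi$, and $o(T\alpha)=j^{-1}(o(\alpha))$.
\item For each $s\in N$, the ordinals $\alpha$ with $o(\alpha)\in s$ form a set of $Q$.
\item In $Q$, every Cantorian set can be well-ordered.
\item If the ordinals fixed by $j$ form an initial segment, then $Q$ satisfies Cantorian Sets.
\end{enumerate}
\end{lemma}

Granting this, take $N$ and $j$ from Theorem~\ref{solovay}. Replacing $j$ by $j^{-1}$ if necessary, we find $\xi<j(\xi)$. By (4), $Q$ is a model of NFA. By (1), $o$ carries a definable class of Cantorian ordinals of $Q$ to a class of fixed ordinals definable in $\seq{N,\in,j}$. That class is coded by some $s\in N$, and (2) turns $s$ into a code in $Q$. So $Q$ is a model of NFB. Theorem~\ref{main} will therefore be proved once we have the main lemma.

\section{The tangled types}\label{tangled}

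\subsection{Introduction to this section}

We define a class $\tau_\alpha$ for each ordinal $\alpha>0$. Whenever $0<\beta<\alpha$, the class $\tau_\alpha$ will serve as a power set of $\tau_\beta$. Its elements will be the finitely supported subclasses of one sort in a homogeneous structure $M_\alpha$. This structure contains a copy of each earlier $M_\beta$. It also carries new functions that make the various power sets the same size. The new functions are defined only at the top sort of each copy. They therefore add no subclasses to anything built from the lower sorts, and this will give comprehension.

We argue in GBC, G\"odel--Bernays set theory with global choice. Global choice is used only to produce automorphisms. The types and their membership relations will have first-order definitions in ZFC.

\subsection{The structures $M_\alpha$}

A \emph{path} is a nonempty, finite, strictly decreasing sequence of ordinals. It runs from its first entry to its last. If $B$ ends where $A$ starts, $B\cdot A$ is their concatenation with the common entry written once. If $A$ ends in a positive ordinal, we call $A$ and $A\cat0$ \emph{partners}. Each path that starts with a positive ordinal has exactly one partner.

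By recursion on $\alpha>0$ we define a set $K_\alpha$ of labels, a class structure $M_\alpha$, and a set $P_\alpha$. Put
\[ K_\alpha=\{\emptyset\}\cup\{\seq{\beta,S}\mid 0<\beta<\alpha,\ S\subseteq P_\beta\}. \]
The \emph{points} of $M_\alpha$ are the pairs $(A,u)$, where $A$ is a path starting at $\alpha$ and $u$ is any set. We call $A$ the \emph{sort} of the point. The points of sort $\seq\alpha$ are \emph{top} points, and the others are \emph{low}.

Read each set $u$ as a triple $\seq{k_u,s_u,w_u}$, with all three entries empty if $u$ is not a triple. We put a graph on the points, and give each point a \emph{label} and a finite \emph{list} of points, as follows.
\begin{enumerate}
\item $(A,u)$ and $(A',v)$ are \emph{adjacent} iff $A$ and $A'$ are partners and either $u\in w_v$ or $v\in w_u$.
\item Consider a low point $(A\cat\gamma,u)$, where $A$ ends in $\beta$. Suppose that $k_u\in K_\beta$ and that $s_u$ is a finite sequence of pairs $(B_i,v_i)$, each $B_i$ being a path that starts below $\beta$. Then the point has label $k_u$, and its list is the sequence of points $(A\cat B_i,v_i)$.
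\item Every other point has label $\emptyset$ and the empty list.
\end{enumerate}
Thus the labels \emph{allowed} in the sort $A\cat\gamma$ are the elements of $K_\beta$. The allowed lists are all finite sequences of points whose sorts properly extend $A$. In the top sort only the label $\emptyset$ and the empty list are allowed. Lists contain only low points.

A set of points is \emph{closed} if it contains the entries of the list of each of its members. Let the rank of $(A,u)$ mean the rank of $u$. The entries of a list have smaller rank than its owner, so every finite set has a finite closure.

The \emph{pattern} of a finite sequence $a$ of points is the isomorphism type of its closure, with $a$ distinguished. Here and below, isomorphisms preserve sorts, labels, lists, adjacency and non-adjacency. We code a pattern by the finite set of its copies on a natural number. There are only set many sorts and labels in $M_\alpha$, so the patterns form a set. This set is $P_\alpha$. Since $M_\alpha$ is defined by a fixed formula from $\seq{K_\beta\mid 0<\beta\le\alpha}$, the recursion is an ordinary recursion on sets.

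For a path $B$ from $\alpha$ to $\beta>0$, define
\[ \iota_B:M_\beta\to M_\alpha,\qquad \iota_B(A,u)=(B\cdot A,u). \]
The following facts are immediate from the definitions.
\begin{itemize}
\item[(E1)] The range of $\iota_B$ is a union of sorts and contains all neighbours of its points. The map $\iota_B$ preserves adjacency and non-adjacency.
\item[(E2)] $\iota_B$ preserves the labels and lists of low points. Hence it takes closed sets of low points to closed sets, and preimages of closed sets are closed.
\end{itemize}

\subsection{Homogeneity}

\begin{lemma}\label{point}
Let $E$ be a set of points of $M_\alpha$, let $A$ be a sort, and let $Y\subseteq E$ lie in the partner of $A$. Given a label and a list allowed in $A$, there is a point of sort $A$ outside $E$ that has this label and list and whose neighbours in $E$ are exactly the members of $Y$.
\end{lemma}

\begin{proof}
Take $u=\seq{k,s,w}$, where $k$ and $s$ encode the label and the list. Let $w$ consist of the second coordinates of the members of $Y$, together with one set whose rank exceeds the ranks of all points of $E$. Then $(A,u)$ works.
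\end{proof}

A \emph{partial isomorphism} is an isomorphism between closed sets of points. Let $G_\alpha$ be the collection of class automorphisms of $M_\alpha$.

\begin{lemma}\label{homog}
Every partial isomorphism of $M_\alpha$ extends to a member of $G_\alpha$.
\end{lemma}

\begin{proof}
Let $\pi$ have domain $E$, and let $p\notin E$ have its list in $E$. By Lemma~\ref{point} there is $q\notin\pi E$ with the sort and label of $p$, whose list and whose neighbours in $\pi E$ are the images of those of $p$ in $E$. Then $\pi\cup\{\seq{p,q}\}$ is a partial isomorphism. Any point can be put into the domain by finitely many such steps, adding its closure in order of rank. The same holds for the range. Now go back and forth along a global well-ordering, taking unions at limit stages.
\end{proof}

In particular, two finite sequences are conjugate under $G_\alpha$ iff they have the same pattern. By (E1) and (E2), each $g\in G_\alpha$ induces an automorphism $g_B=\iota_B^{-1}g\,\iota_B\in G_\beta$. We have $(g_B)_A=g_{B\cdot A}$.

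\subsection{The types}

Suppose that $G_\alpha$ acts on some kind of object. A set $F$ of points \emph{supports} $x$ if every $g$ that fixes $F$ pointwise fixes $x$. We call $x$ \emph{supported} if it has a finite support. Such a support can always be taken closed.

Let $\tau_\alpha$ consist of the supported subclasses of the sort $\seq{\alpha,0}$. By Lemma~\ref{homog}, these are exactly the classes
\[ [S,a]=\{p\text{ of sort }\seq{\alpha,0}\mid \text{the pattern of }a\cat p\text{ is in }S\}, \]
where $S\subseteq P_\alpha$ and $a$ is a finite sequence of points. We represent each such class by the set of its names $\seq{S,a}$ of least rank. Then $\tau_\alpha$ is a definable class of sets. The action of $G_\alpha$ is given by $g[S,a]=[S,ga]$.

If $A$ runs from $\alpha$ to $\gamma>0$, then $g\in G_\alpha$ acts on $\tau_\gamma$ \emph{along $A$}, by way of $g_A$. The element $[S,a]$ is supported along $A$ by the entries of $\iota_A(a)$.

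Let $b$ enumerate a finite set $F\subseteq M_\alpha$. The orbit of $[S,a]\in\tau_\gamma$ under the pointwise stabilizer of $F$ is determined by $S$ and the pattern of $b\cat\iota_A(a)$. These data range over a set. This has two consequences.
\begin{itemize}
\item[(S1)] The elements of $\tau_\gamma$ supported along $A$ by a given finite set form a set.
\item[(S2)] Every supported subclass of $\tau_\gamma$, and likewise of a finite product of types, is first-order definable from set parameters.
\end{itemize}
Also, $g[S,a]$ depends only on the restriction of $g$ to a finite closed set. By Lemma~\ref{homog}, such restrictions are exactly the finite partial isomorphisms. So all our statements about supports have first-order formulations.

\subsection{Membership}

\begin{lemma}\label{ext}
For $0<\beta<\alpha$ there is a uniformly definable, $G_\alpha$-equivariant bijection $\ext_\beta$ from $\tau_\alpha$ onto the subclasses of $\tau_\beta$ that are supported along $\seq{\alpha,\beta}$.
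\end{lemma}

\begin{proof}
Let $D$ be the sort $\seq{\alpha,0}$, and write $\iota$ for $\iota_{\seq{\alpha,\beta}}$. We define partial maps $\sigma$ from $D$ to $\tau_\beta$ and $\rho$ from $\tau_\beta$ to $D$.

If $p\in D$ has label $\seq{\beta,S}$ and list $\iota(a)$, put $\sigma(p)=[S,a]$.

For a top point $p$ of $M_\beta$, let $n(p)$ be the class of its neighbours. It lies in the sort $\seq{\beta,0}$ and is supported by $\{p\}$, so $n(p)\in\tau_\beta$. By Lemma~\ref{point}, the map $n$ is injective. If the list of $\iota(p)$ in $M_\alpha$ is $\seq q$ with $q\in D$, put $\rho(n(p))=q$.

Both maps are equivariant, and both are onto by Lemma~\ref{point}. Taking preimages thus gives equivariant injections in both directions between $\tau_\alpha$ and the supported subclasses of $\tau_\beta$. We apply the Schr\"oder--Bernstein construction. For $z\in\tau_\alpha$ let $h(z)=\sigma^{-1}[\rho^{-1}[z]]$. Then $h$ is an injection of $\tau_\alpha$ into
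\[ I=\{z\in\tau_\alpha\mid z=\sigma^{-1}[\sigma[z]]\}. \]
Let $Z=\bigcup_{m<\omega}h^m[\tau_\alpha\setminus I]$. The map that is $h$ on $Z$ and the identity elsewhere is a bijection of $\tau_\alpha$ with $I$. Follow it by $z\mapsto\sigma[z]$, which is a bijection of $I$ with the supported subclasses of $\tau_\beta$. Each step is definable and equivariant.
\end{proof}

For $x\in\tau_\beta$ and $y\in\tau_\alpha$, write $x\in_{\beta\alpha}y$ if $x\in\ext_\beta(y)$.

\subsection{Comprehension}

\begin{lemma}\label{descent}
Let $B$ run from $\alpha$ to $\beta>0$. Let $F\subseteq M_\alpha$ be finite and closed, and let $E$ be a finite closed set of low points of $M_\beta$. If $g\in G_\beta$ fixes $\iota_B^{-1}[F]$ pointwise, then there is $h\in G_\alpha$ that fixes $F$ pointwise and is such that $h_B$ agrees with $g$ on $E$.
\end{lemma}

\begin{proof}
Let $\pi$ be the identity on $F$, and let it send $\iota_B(p)$ to $\iota_B(gp)$ for $p\in E$. Since $g$ fixes $\iota_B^{-1}[F]$, the map $\pi$ is well defined and injective. By (E2), its domain and range are closed, and it preserves labels and lists. By (E1), a point of $F$ outside the range of $\iota_B$ has no neighbour in that range. Within that range, $\pi$ agrees with $\iota_Bg\iota_B^{-1}$. So $\pi$ preserves adjacency and non-adjacency. Apply Lemma~\ref{homog}.
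\end{proof}

\begin{theorem}\label{compr}
Let $A=\seq{\alpha_m,\ldots,\alpha_1,\alpha_0}$ be a path with $m\ge1$ and $\alpha_0>0$. Every subclass $X$ of $\tau_{\alpha_0}$ that is supported along $A$ equals $\ext_{\alpha_0}(y)$ for a unique $y\in\tau_{\alpha_1}$.
\end{theorem}

\begin{proof}
Let $F$ be a finite closed support of $X$, and put $B=\seq{\alpha_m,\ldots,\alpha_1}$. By Lemma~\ref{ext}, it suffices to show that $\iota_B^{-1}[F]$ supports $X$ along $\seq{\alpha_1,\alpha_0}$. Let $g\in G_{\alpha_1}$ fix this set pointwise, and let $x=[S,a]\in X$. The closure $E$ of $\iota_{\seq{\alpha_1,\alpha_0}}(a)$ consists of low points of $M_{\alpha_1}$ and supports $x$. For $h$ as in Lemma~\ref{descent} we get $gx=hx\in X$. The same applies to $g^{-1}$.
\end{proof}

Along any such path, $G_{\alpha_m}$ preserves the relations $\in_{\alpha_i\alpha_{i+1}}$, and every element of every $\tau_{\alpha_i}$ is supported. So every class defined by a typed formula with parameters is supported. By Theorem~\ref{compr}, the types $\tau_{\alpha_0},\ldots,\tau_{\alpha_m}$ satisfy the extensionality and comprehension axioms of simple type theory.

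\section{Using the automorphism}\label{auto}

\subsection{Introduction to this section}

An automorphism that shifts the types turns them into a model of NF, as in the constructions of Specker \cite{Sp62} and Boffa \cite{Bof}. The difficulty is with Cantorian sets that might not be well-orderable. We attach a natural number, the depth, to every set that is not well-orderable. Equipotent sets will have the same depth, but passing to $USC(X)$ will change its parity. The use of parity recalls Specker's refutation of Choice \cite{Sp53}.

For the next two subsections we continue to work in GBC.

\subsection{Least supports}

The first two lemmas are the familiar arguments for structures with free amalgamation.

\begin{lemma}\label{copy}
Let $D,E,E^*$ be finite closed subsets of $M_\alpha$ with $D\subseteq E\cap E^*$. There is $g\in G_\alpha$, fixing $D$ pointwise, such that $g[E\setminus D]$ is disjoint from $E^*$ and has no neighbours in $E^*\setminus D$.
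\end{lemma}

\begin{proof}
Treat the points of $E\setminus D$ in order of rank. For each, use Lemma~\ref{point} to choose an image outside $E^*$ and the earlier images. Give it the same sort and label, the image list, the required neighbours in $D$ and among the earlier images, and no neighbours in $E^*\setminus D$. Then apply Lemma~\ref{homog}.
\end{proof}

\begin{lemma}\label{meet}
If finite closed sets $E$ and $F$ both support $x\in\tau_\gamma$ along $A$, then so does $D=E\cap F$.
\end{lemma}

\begin{proof}
By Lemma~\ref{copy}, there is $k$ fixing $F$ pointwise such that $k[E\setminus F]$ is disjoint from $E\cup F$ and has no neighbours in $E\setminus F$. Then $E'=kE$ supports $kx=x$. Also $E\cap E'=D$, and there are no edges between $E\setminus D$ and $E'\setminus D$.

Let $g$ fix $D$ pointwise. By Lemma~\ref{copy} again, there is $l$ fixing $D$ pointwise such that, for $E''=lE'$, the set $E''\setminus D$ is disjoint from $E\cup gE$ and has no neighbours in $(E\cup gE)\setminus D$. The union of $l{\restriction}E'$ with the identity on $E$ is a partial isomorphism. An automorphism extending it fixes $x$ and carries $E'$ to $E''$. So $E''$ supports $x$.

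The union of $g{\restriction}E$ with the identity on $E''$ is also a partial isomorphism. Extend it to $h$. Then $hx=x$ because $h$ fixes $E''$ pointwise, and $hx=gx$ because $h$ and $g$ agree on $E$.
\end{proof}

So $x$ has a least finite closed support along $A$. We denote it by $\supp_A(x)$.

\begin{lemma}\label{suppshift}
Let $B$ run from $\alpha$ to $\beta$, and let $A$ be a path of length at least $2$ from $\beta$ to $\gamma>0$. Then $\supp_{B\cdot A}(x)=\iota_B[\supp_A(x)]$ for all $x\in\tau_\gamma$.
\end{lemma}

\begin{proof}
Put $E=\supp_A(x)$. Since $x$ has a closed support made of low points, $E$ consists of low points. So $\iota_B[E]$ is closed, and it supports $x$ along $B\cdot A$. Hence $\supp_{B\cdot A}(x)=\iota_B[E_0]$ for some closed $E_0\subseteq E$.

Let $g\in G_\beta$ fix $E_0$ pointwise. Lemma~\ref{descent}, with $F=\iota_B[E_0]$, gives $h$ with $gx=hx=x$. Thus $E_0$ supports $x$ along $A$, and $E_0=E$.
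\end{proof}

\subsection{Depth}

Let $A$ be a path of length at least $2$ from $\alpha$ to $\gamma>0$, and let $X\subseteq\tau_\gamma$ be supported along $A$. Put
\[ U_A(X)=\bigcup_{x\in X}\supp_A(x). \]
The \emph{depth} $d_A(X)$ is the least length of a sort that contains infinitely many points of $U_A(X)$. If there is no such sort, the depth is undefined. In the equations below, one side is defined iff the other is.

\begin{lemma}\label{depth}
\begin{enumerate}
\item If $d_A(X)$ is undefined, then one finite set supports every member of $X$ along $A$.
\item If $\alpha'>\alpha$, then $d_{\alpha'\cat A}(X)=d_A(X)+1$.
\item Let $A'$ be a path of length at least $2$ from $\alpha$ to $\gamma'>0$. Suppose that $f$ is a bijection from $X$ onto $Y\subseteq\tau_{\gamma'}$ that is supported for the action along $A$ and $A'$. Then $d_A(X)=d_{A'}(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $F$ be a finite closed support of $X$. The class $U_A(X)$ is invariant under the pointwise stabilizer of $F$. By Lemma~\ref{copy}, a point outside $F$ has infinitely many images under this stabilizer, all of the same sort. So $U_A(X)\subseteq F$.

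(2) By Lemma~\ref{suppshift}, $U_{\alpha'\cat A}(X)$ is the image of $U_A(X)$ under $\iota_{\seq{\alpha',\alpha}}$. This map lengthens every sort by one.

(3) Let $F$ be a finite closed support of $f$. Then $F\cup\supp_A(x)$ supports $f(x)$, so $U_{A'}(Y)\subseteq F\cup U_A(X)$. By symmetry, $U_A(X)$ and $U_{A'}(Y)$ agree outside $F$.
\end{proof}

\subsection{The model $Q$}

Fix $N$, $j$ and $\xi$ as in Lemma~\ref{mainlemma}. We shall define $Q$ and $o$ by fixed formulas, so the assertions of that lemma are first-order properties of $\seq{N,\in,j,\xi}$. We may therefore assume that $N$ is countable. Then $N$ is the set part of a model of GBC \cite{Fel}, and we apply the preceding results inside that model. We apply $j$ only to notions that are first-order definable in $N$.

For each standard integer $t$, put $\xi_t=j^t(\xi)$. Then $j$ maps $\tau_{\xi_t}$ onto $\tau_{\xi_{t+1}}$, and it carries each of the relations $\in_{\xi_t\xi_{t+1}}$ to the next. The universe of $Q$ is $\tau_{\xi_0}$, and its membership relation is
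\[ x\eps y\iff x\in_{\xi_0\xi_1}j(y). \]

Call a subclass of a finite product of the $\tau_{\xi_t}$ \emph{symmetric} if, for some large enough standard $m$, it is supported when $G_{\xi_m}$ acts on each $\tau_{\xi_t}$ along $\seq{\xi_m,\xi_{m-1},\ldots,\xi_t}$. Every larger $m$ then works too. Symmetric classes are definable in $N$, by (S2). They are closed under first-order operations, and under images by $j$ and $j^{-1}$.

Let $\varphi(x_1,\ldots,x_k)$ be stratified, with $x_i$ of type $t_i$. By induction on $\varphi$, it holds in $Q$ iff the corresponding typed formula holds of $j^{t_1}(x_1),\ldots,j^{t_k}(x_k)$, with type $t$ interpreted as $\tau_{\xi_t}$. So a stratified formula with parameters defines a symmetric subclass of $\tau_{\xi_0}$, as we see by giving its free variable type $0$. By Theorem~\ref{compr}, the symmetric subclasses of $\tau_{\xi_0}$ are exactly the classes $\{x\mid x\eps y\}$, and $y$ is unique. \emph{Thus $Q$ is a model of NF.}

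From now on we identify a set of $Q$ with the class of its $\varepsilon$-members. A binary relation on $Q$ is given by a set of $Q$ iff it is symmetric. One direction follows from the translation above. For the other, apply Theorem~\ref{compr} to the corresponding class of typed Kuratowski pairs in $\tau_{\xi_2}$.

Let $e:\tau_{\xi_{-1}}\to\tau_{\xi_0}$ be the typed singleton map. It is a symmetric injection, and the singleton of $x$ in $Q$ is $e(j^{-1}x)$. So for a set $X$ of $Q$:
\begin{itemize}
\item[(C1)] $X$ is Cantorian iff there is a symmetric bijection from $X$ onto $j^{-1}X$.
\item[(C2)] $X$ is strongly Cantorian iff the restriction of $j^{-1}$ to $X$ is a symmetric class.
\end{itemize}

Call a class $X\subseteq\tau_{\xi_t}$ \emph{rigid} if, for some $m$, one finite set supports all its members along $\seq{\xi_m,\ldots,\xi_t}$. By (S1), a rigid class is a set of $N$. Every subset of it in $N$ is symmetric, and so is every relation in $N$ between rigid sets. In particular, a rigid subset of $\tau_{\xi_0}$ can be well-ordered in $Q$.

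\subsection{Proof of the main lemma}

\emph{Clauses (1) and (2).} Let $R$ be a well-ordering of $X$ in $Q$, and let $F$ be a finite support of $X$ and $R$. Each orbit in $X$ of the pointwise stabilizer of $F$ is symmetric. It therefore has an $R$-least element, which the stabilizer must fix. So each orbit is a single point, and $X$ is rigid. (The corresponding observation for their models is in \cite{HW}.) All subsets of $X$ in $N$ are then sets of $Q$, so $R$ is a well-ordering in $N$.

If $\alpha$ is the ordinal of $R$ in $Q$, let $o(\alpha)$ be the order type of $R$ in $N$. Isomorphisms between rigid sets are the same in $Q$ and in $N$. Hence $o$ is well defined, and it is an order isomorphism onto an initial segment. The singleton image of $R$ is isomorphic by way of $e$ to $j^{-1}R$, so $o(T\alpha)=j^{-1}(o(\alpha))$.

For $k\in K_\xi$, consider the class of points of sort $\seq{\xi,0}$ with label $k$. These classes are distinct elements of $\tau_\xi$ with empty support. Since $|K_\xi|\ge|\xi|$, the range of $o$ contains $\xi$.

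Let $t$ be the type of an ordinal whose well-orderings order objects of type $0$. The map $j^t(\alpha)\mapsto o(\alpha)$ is definable in $N$: it sends an ordinal of the typed structure to the order type of its members. It is also invariant under $G_{\xi_t}$. So for $s\in N$ the class $\{j^t(\alpha)\mid o(\alpha)\in s\}$ is symmetric. Its image under $j^{-t}$ is the set required in (2).

\emph{Clause (3).} Let $X$ be Cantorian, and take $f:X\to j^{-1}X$ as in (C1). Choose $m\ge1$ so that $X$ and $f$ are supported for $G_{\xi_m}$. Put $A=\seq{\xi_m,\ldots,\xi_0}$. The path $\seq{\xi_m,\ldots,\xi_{-1}}$ is then $\xi_m\cat j^{-1}(A)$. If $d=d_A(X)$ were defined, parts (3) and (2) of Lemma~\ref{depth} would give
\[ d=d_{\xi_m\cat j^{-1}(A)}(j^{-1}X)=d_{j^{-1}(A)}(j^{-1}X)+1=j^{-1}(d)+1. \]
This is impossible, since $j$ preserves the parity of natural numbers of $N$. So $d_A(X)$ is undefined. By Lemma~\ref{depth}(1), $X$ is rigid, and so it can be well-ordered in $Q$.

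\emph{Clause (4).} Let $X$ be Cantorian. We have just seen that $X$ is a rigid set of $N$, and hence so is $j^{-1}X$. Let $\delta$ be the cardinality of $X$ in $N$. By (C1), $j^{-1}(\delta)=\delta$. By hypothesis, $j$ then fixes every ordinal below $\delta$. Take a bijection $b:\delta\to X$ in $N$. For $i<\delta$ we have
\[ j^{-1}(b(i))=(j^{-1}b)(i). \]
So the restriction of $j^{-1}$ to $X$ is $(j^{-1}b)\circ b^{-1}$. This is a set of $N$ that relates two rigid sets, so it is symmetric. By (C2), $X$ is strongly Cantorian.

This proves Lemma~\ref{mainlemma}, and with it Theorem~\ref{main}. \qed

\section{Postscript: NF, NFA and NFM}\label{post}

We prove the three parts of Theorem~\ref{others}.

\subsection{NF}

NF proves Infinity, so it interprets TSTI. For the converse, Mathias \cite{Mat} shows that TSTI is equiconsistent with Mac Lane set theory augmented by the Kripke--Platek axioms and $V=L$. Work in that theory. For each standard $n$, it proves that $\mu=\aleph_{n+1}$ exists and is regular, that GCH holds, and that $H_\mu=L_\mu$ has size $\mu$.

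Carry out Section~\ref{tangled} for $1\le\alpha\le n$, reading ``set'' as ``element of $H_\mu$'' and ``class'' as ``subset of $H_\mu$''. The elements of $\tau_\alpha$ can now be taken to be the supported subsets themselves. By induction, $K_\alpha$ and $P_\alpha$ have size at most $\aleph_{\alpha-1}$, so all labels and names lie in $H_\mu$. Lemma~\ref{point} needs only the regularity of $\mu$, and the back-and-forth in Lemma~\ref{homog} has length $\mu$. All quantifiers can be bounded by finitely iterated power sets of $H_\mu$. So we obtain $\tau_1,\ldots,\tau_n$, every increasing subsequence of which satisfies the corresponding axioms of simple type theory.

We finish with the Ramsey argument of Jensen and Holmes \cite{Jen,H95}. Consider finitely many axioms of type theory and finitely many ambiguity axioms $\varphi\leftrightarrow\varphi^+$, where $\varphi^+$ is the sentence $\varphi$ with all types raised by one. Suppose that they mention only the types $0,\ldots,k$. Colour each $k$-element subset of $\{1,\ldots,n\}$ by the truth values that the sentences $\varphi$ take in the corresponding types. If $n$ is large enough, there is a homogeneous set of size $k+1$, and it gives a model of the given axioms. So if TSTI is consistent, then so is type theory with full ambiguity. By Specker's theorem \cite{Sp62}, NF is then consistent.

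\subsection{NFA}

Suppose that NFUA is consistent. Then so is ZFC with the scheme of $n$-Mahlo cardinals. By Enayat \cite[Theorem A]{En04} (see also \cite[Sections 3 and 4]{En26}), some model of ZFC then has a proper elementary end extension $N$ with an automorphism whose fixed points are exactly the original model. Lemma~\ref{mainlemma}(4) gives a model of NFA.

Conversely, work in a model of NFA. G\"odel's enumeration of the constructible sets can be coded as a relation on the ordinals by a stratified recursion, without choice. This gives a structure $L$ satisfying condensation. Let $\gamma$ be the least ordinal outside the range of $T$. Then $T$ induces an isomorphism of $L$ onto $L_\gamma$. Since $T\gamma<\gamma$ and $\gamma$ is an initial ordinal, all constructible subsets of $L_{T\gamma}$ lie in $L_\gamma$.

Apply the construction of \cite[Section 3.3]{Sol} with $T$ in place of $j^{-1}$. The universe is $L_\gamma$, the sets are the $y\subseteq L_{T\gamma}$, and $x$ is a member of such a $y$ iff $T(x)\in y$. Pairs are the Kuratowski pairs of $L$. A stratified formula with types in $[0,k]$ becomes a formula about $L$ when each variable $x$ of type $t$ is replaced by $T^{k-t}(x)$. This gives comprehension. Infinity and Choice are inherited from $L$, so we have a model of NFU.

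If $y$ is Cantorian in this model, then $y$ and $T(y)$ have the same cardinality $\delta$ in $L$. Thus $T\delta=\delta$. By Cantorian Sets in the original model, $T$ fixes every ordinal below $\delta$. For a constructible bijection $b:\delta\to y$, the restriction of $T$ to $y$ is then $T(b)\circ b^{-1}$, which is constructible. So $y$ is strongly Cantorian, and the model satisfies NFUA.

\subsection{NFM}

We adapt Holmes's argument \cite{H01} to show that NFM is equiconsistent with KMU.

In NFB, Lemma~\ref{C}(2) gives induction on the natural numbers for all formulas. So $T^n(\Omega)$ is defined for all $n$, by means of finite sequences. These ordinals are decreasing and non-Cantorian.

Now assume Large Ordinals. Let $a$ code a definable subclass of $C$. The sets $a$ and $T[a]$ agree on $C$. By Lemma~\ref{C}(1), they agree below some non-Cantorian $\delta$. Once $T^n(\Omega)<\delta$, the truth value of $T^n(\Omega)\in a$ therefore no longer changes with $n$. Put the class into $U$ if this value is ``true''. Two codes for one class agree below a non-Cantorian ordinal, so $U$ is a well-defined nonprincipal ultrafilter. Given a definable family of classes indexed by the ordinals below some $\alpha\in C$, apply the same reasoning to a single code for the family. This gives one $\delta$ that works for all its members. So $U$ is $\kappa$-complete.

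Repeat Section~\ref{unroll} with $L[U]$ in place of $L$. That section needs condensation only for hulls that include $\kappa+1$. Such condensation holds for $L[U]$, since the collapse fixes subsets of $\kappa$. We obtain a model $W$ of $\ZFCm$ with $U$ allowed in the schemes and with a definable well-ordering. By the completeness of $U$, there is no $\kappa$-sequence of distinct subsets of any $\alpha<\kappa$, so $\kappa$ is strongly inaccessible in $W$. Then $V_\kappa^W$, with its subsets in $W$ and with $U$, is a model of KMU.

Conversely, a model of KMU yields such a $W$ by the same construction. Work in $W$, and replace $U$ by a normal ultrafilter in the usual way. Let $N$ be the iterated ultrapower of $V_\kappa$ along the integers. Its elements have the form $f(c_i,\ldots,c_{i+n-1})$ with $f:[\kappa]^n\to V_\kappa$. A statement holds of the generators $c_i$ iff it holds of all increasing tuples from some member of $U$. Let $j$ be the shift $c_i\mapsto c_{i+1}$.

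An element fixed by $j$ is fixed by all its powers, so its function $f$ is constant on the tuples from some member of $U$. Thus the fixed points form the initial segment $V_\kappa$. Each $A\subseteq\kappa$ is coded by the value at $c_0$ of $\alpha\mapsto A\cap\alpha$. Since $\seq{N,\in,j}$ is definable in $\seq{W,U}$, both conditions in Theorem~\ref{solovay} hold. So the model $Q$ of the main lemma satisfies NFB.

Every ordinal of $N$ lies below some $c_i$. By normality, every ordinal moved by $j$ lies above some $c_i$. By induction in $W$, we have $o(T^n(\Omega))=j^{-n}(o(\Omega))$, and so these ordinals eventually fall below each $c_i$. Hence $Q$ satisfies Large Ordinals. This completes the proof of Theorem~\ref{others}. \qed

\end{document}
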